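\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dist}{\operatorname{dist}}

\title{A single smooth flow for mixing beyond the Batchelor scale at every small diffusivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Coherent structures are the parts of a flow that exchange material most slowly with their surroundings. Their lifetimes under advection and diffusion are governed by the second singular value of a transfer operator. Over a fixed time interval and for small diffusion, Froyland and Kwok related this operator to a dynamic Laplacian, and hence to the stretching of material interfaces. Over long intervals the prevailing expectation is the \emph{Batchelor scale conjecture}: filaments stop thinning at widths of order $\sqrt\kappa$, so that the slowest decay rate in a given smooth flow stays bounded as the diffusivity $\kappa$ tends to zero.

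We show that this can fail at all small diffusivities at once. Given $d\ge2$ and $\gamma<1/9$, we construct one explicit incompressible flow on $\T^d$, independent of $\kappa$ and with bounded gradient, in which for every small $\kappa$ every mean-zero solution decays at an exponential rate of at least $\kappa^{-\gamma}$. Moreover, (i) with all derivatives of the velocity bounded, any prescribed rate $\kappa^{-o(1)}$ is attained, (ii) the flow may be taken stationary and ergodic in time, and (iii) the flow is not chaotic, and its dynamic Cheeger constant grows at most polynomially.
\end{abstract}

\section{Introduction}

A basic aim of the theory of transport is to find the structures in a flow that resist mixing, and to say how long they last. Transfer operator methods define these structures as almost-invariant sets \cite{DJ} or, under general time dependence, as coherent sets \cite{FLS,F13}. Dynamic isoperimetry \cite{F15} defines them as sets whose boundaries stay small. Froyland and Kwok \cite{FK} developed the geometric theory on weighted manifolds and showed that its dynamic Laplacian is the small-diffusion limit of the probabilistic construction. Karrasch and Schilling \cite{KS} proved a corresponding expansion of the leading singular value. In these results the time interval is fixed while the diffusion is removed.

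The lifetime of the most persistent structure is a question about the opposite order of limits. Batchelor \cite{Bat} argued that strain and diffusion balance at a length proportional to $\sqrt\kappa$. A pattern of that width decays at a rate independent of $\kappa$. Such persistent patterns are seen in simulations \cite{Pie}, and theories based on Lagrangian stretching predict their decay rates \cite{AFOG,HV}. Miles and Doering \cite{MD} conjectured that this limit on filamentation applies to regular incompressible flows in general. For random flows the conjecture says that the top Lyapunov exponent of the advection--diffusion equation is bounded below uniformly in $\kappa$; see \cite{HPRY}.

For general flows the classical lower bound on the solution is doubly exponential in time \cite{Poon,MD}. Exponential lower bounds hold for unidirectional shears and for rapidly oscillating flows \cite{HX,AX}. Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY} bounded the decay rate in stochastic Navier--Stokes flows by a negative power of $\kappa$. Stacy \cite{Stacy}, extending work of Chemnitz and Chemnitz, obtained the conjectured uniform bound for white-in-time flows with finitely many modes.

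The closest earlier work is that of Rowan \cite{Rowan}. He constructed flows that admit a superexponentially decaying solution, and these flows are bounded on $\T^2$, Lipschitz on $\T^3$ and smooth on $\T^4$. This refutes the conjecture as a statement about every solution. Each of his flows is tuned to one value of the diffusivity and to one initial condition, and so leaves untouched the question of how the slowest solution in a fixed flow behaves as $\kappa\to0$. \emph{Here we construct a single flow that violates the Batchelor bound (i) for all initial conditions, (ii) for all sufficiently small diffusivities, and (iii) by a power of the diffusivity.}

We turn to a precise description. Let $u$ be a divergence-free velocity field on $\T^d=(\mathbb R/2\pi\Z)^d$, and let $\cL_\kappa(t)$ be the solution operator from time $0$ to time $t$ of
\begin{equation}\label{eq:ad}
\partial_t\theta+u\cdot\nabla\theta=\kappa\triangle\theta .
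\end{equation}
The leading singular value of $\cL_\kappa(t)$ is $1$. The second, $\sigma_\kappa(t)$, is the norm of $\cL_\kappa(t)$ on mean-zero functions. In its weakest form the Batchelor scale conjecture asserts that if $u$ has bounded gradient and does not depend on $\kappa$, then
\begin{equation}\label{eq:conj}
\liminf_{\kappa\to0}\ \liminf_{t\to\infty}\ \Big(-\frac1t\log\sigma_\kappa(t)\Big)<\infty .
\end{equation}
For every $d\ge2$ and $\gamma<1/9$ we construct such a $u$ with
\begin{equation}\label{eq:intro}
\sigma_\kappa(t)\le\exp\big(-\kappa^{-\gamma}t\big)\qquad\text{for all }0<\kappa\le\kappa_0\text{ and all }t\ge1/\kappa .
\end{equation}
Polynomial rates persist with any finite number of bounded derivatives. With all derivatives bounded we obtain any rate of the form $\kappa^{-o(1)}$. To our knowledge these are the first counterexamples to \eqref{eq:conj}.

The flow is made of shears of two kinds. The first kind uses Kelvin's damping by linear shear \cite{Kelvin} to remove high wavenumbers, at a rate proportional to the wavenumber. The second kind expels the low wavenumbers. It imitates a toral automorphism, which with pulsed diffusion gives doubly exponential decay \cite{FI}. No flow generates such an automorphism, and any imitation has defects that scatter material back to large scales. The new idea is to place identical defects in pairs, half a wavelength out of phase. Their contributions then cancel along every Brownian path that is not too long, whatever the value of $\kappa$. Together the two kinds of shear force the solution through a sequence of finer and finer periodic functions. This cascade resembles the self-similar mixers of \cite{ACM,EZ}, but it is accurate up to Gaussian tails in the presence of diffusion.

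Section \ref{sec:primer} collects background on shear flows, and Section \ref{sec:main} states the main theorems. Section \ref{sec:constr} describes the construction. Section \ref{sec:geom} compares the result with dynamic isoperimetry. The longer proofs are in the appendices.

\section{Primer on advection and diffusion in shear flows}\label{sec:primer}

Let $\mu$ be normalised Lebesgue measure on $\T^d$, let $\|\cdot\|$ be the norm of $L^2(\mu)$, and let $L^2_0$ be the subspace of mean-zero functions. All velocity fields are real, smooth and divergence-free. Solution operators of \eqref{eq:ad} are therefore contractions on $L^2$ that preserve $L^2_0$. We write $\Phi^{s,t}$ for the flow map of $u$ from time $s$ to time $t$. An operator \emph{conserves} a function of the wavevector $k\in\Z^d$ if it commutes with the orthogonal projection onto the span of the modes $e^{\ii k\cdot x}$ in each level set of that function.

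A \emph{pulse} is a velocity field of the form
\begin{equation}\label{eq:pulse}
u(t,x)=b(t)\,v(x_j)\,e_i,\qquad 0\le t\le T,\quad i\ne j .
\end{equation}
Its flow map is $x\mapsto x+(\int_0^Tb)\,v(x_j)e_i$. Its solution operator conserves $k_l$ for all $l\ne j$. If $v$ has period $2\pi/m$, the operator also conserves $k_j$ modulo $m$. On functions that do not depend on $x_i$ it acts as the heat semigroup.

Expand the solution in Fourier series in all variables except $y=x_j$, with wavevector $k'=(k_l)_{l\ne j}$. The solution operator becomes the orthogonal direct sum of the operators $e^{-\kappa|k'|^2T}K$, where $K$ solves $\partial_t\phi=\kappa\phi''-\ii k_i b(t)v(y)\phi$ on the circle. We use the Feynman--Kac formula for $K$, as is common for shear flows (compare \cite{CZD}):
\begin{equation}\label{eq:fk}
K\phi(y)=\E\Big[\phi(y+B_T)\exp\Big(-\ii k_i\int_0^Tb(T-t)\,v(y+B_t)\,dt\Big)\Big].
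\end{equation}
Here $B$ is a Brownian motion with $B_0=0$ and variance $2\kappa t$. Formula \eqref{eq:fk} shows that $K$ is a contraction on $L^1(\T)$ and on $L^\infty(\T)$. The reflection principle gives
\begin{equation}\label{eq:exit}
\mathbb P\Big(\sup_{t\le T}|B_t|\ge\delta\Big)\le2\exp\Big(-\frac{\delta^2}{4\kappa T}\Big).
\end{equation}

Throughout, $\beta$ is a fixed smooth nonnegative function with compact support in $(0,1)$ and integral $1$. We put $c_\beta=\int_0^1(\beta-1)^2>0$.

\subsection{Linear shear applied and then undone}\label{sec:example}

Suppose for a moment that $v$ is affine on the real line with slope $\lambda$, and take $b(t)=\beta'(t/T)$. Since $b$ has integral zero, the pulse returns every particle to its starting point. Integration by parts gives
\[
\int_0^Tb(T-t)\,v(y+B_t)\,dt=\lambda TB_T+\lambda T\int_0^T\big(\beta(1-t/T)-1\big)\,dB_t .
\]
The last term is a centred Gaussian variable with variance $2c_\beta\kappa\lambda^2T^3$. It is independent of $B_T$, because $\beta-1$ has integral zero. Conditioning on $B_T$ in \eqref{eq:fk}, we obtain
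\begin{equation}\label{eq:kelvin}
|K\phi(y)|\le\exp\big(-c_\beta\kappa k_i^2\lambda^2T^3\big)\,\|\phi\|_\infty .
\end{equation}
Thus a shear can damp strongly without producing any net deformation. On the circle a nonconstant profile cannot be affine everywhere, and Section \ref{sec:constr} deals with the regions where it bends.

\section{The decay of coherent structures at small diffusivity}\label{sec:main}

For measurable $A,A'\subset\T^d$, the excess probability that a diffusing particle travels from $A$ to $A'$ satisfies
\begin{equation}\label{eq:sets}
\big|\langle\cL_\kappa(t)\mathbf 1_A,\mathbf 1_{A'}\rangle-\mu(A)\mu(A')\big|\le\tfrac14\sigma_\kappa(t).
\end{equation}
This follows by subtracting the means from the two indicator functions. An upper bound on $\sigma_\kappa(t)$ therefore limits the coherence of every pair of sets.

\begin{definition}
The \emph{slowest decay rate} of $u$ at diffusivity $\kappa$ is
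\[
g(\kappa)=\liminf_{t\to\infty}\Big(-\frac1t\log\sigma_\kappa(t)\Big).
\]
A pair $(r,R)$, where $R:(0,1]\to[1,\infty)$, is \emph{admissible} if either
\begin{enumerate}
\item[(a)] $r\ge1$ is an integer and $R(\kappa)=\kappa^{-\gamma}$ with $0<\gamma<1/(2r^2+6r+1)$, or
\item[(b)] $r=\infty$ and $\log R(\kappa)/\log(1/\kappa)\to0$ as $\kappa\to0$.
\end{enumerate}
\end{definition}

\begin{theorem}[Decay beyond the Batchelor rate]\label{thm:main}
Let $d\ge2$ and let $(r,R)$ be admissible. There are constants $\kappa_0,C>0$ and a smooth divergence-free velocity field $u$ on $[0,\infty)\times\T^d$, each of whose space-time derivatives of order at most $r$ is bounded, with the following properties.
\begin{enumerate}
\item For all $0<\kappa\le\kappa_0$ and all $t\ge1/\kappa$,
\[
\sigma_\kappa(t)\le e^{-R(\kappa)t}.
\]
In particular $g(\kappa)\ge R(\kappa)$ for every $0<\kappa\le\kappa_0$.
\item For all $s,t\ge0$ one has $\sup_x|D\Phi^{s,t}(x)|\le C(1+|t-s|)^{12}$. Moreover, $\Phi^{0,t}$ is the identity for an unbounded set of times $t$.
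\end{enumerate}
\end{theorem}
\begin{proof}
This is proved in Appendix \ref{app:main}.
\end{proof}

The case $r=1$ is \eqref{eq:intro}. The choice $R(\kappa)=\exp\sqrt{\log(1/\kappa)}$ in case (b) shows that \eqref{eq:conj} fails for a flow with all derivatives bounded, by more than any power of $\log(1/\kappa)$.

Miles and Doering phrase their conjecture in terms of the filamentation length $\|\theta\|_{H^{-1}}/\|\theta\|$, where $\|\theta\|_{H^{-1}}=\|\nabla\triangle^{-1}\theta\|$. The theorem controls this length in a time-averaged sense.

\begin{corollary}\label{cor:length}
Let $u$ be as in Theorem \ref{thm:main}, let $\Lambda=\sup|\nabla u|$, and let $0<\kappa\le\kappa_0$. Every nonzero mean-zero solution of \eqref{eq:ad} satisfies
\[
\liminf_{t\to\infty}\frac1t\int_0^t\frac{\|\theta(s)\|^2}{\|\theta(s)\|_{H^{-1}}^2}\,ds\ge\frac{R(\kappa)-\Lambda}{\kappa}.
\]
\end{corollary}
\begin{proof}
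By backward uniqueness, $\theta(s)\neq0$ for all $s$. We may take $\theta$ real. With $\psi=(-\triangle)^{-1}\theta$, integration by parts gives
\[
\frac12\frac{d}{dt}\|\theta\|_{H^{-1}}^2=-\kappa\|\theta\|^2+\int\nabla\psi\cdot(\nabla u)\nabla\psi\,d\mu\ge-\kappa\|\theta\|^2-\Lambda\|\theta\|_{H^{-1}}^2 .
\]
Divide by $\|\theta\|_{H^{-1}}^2$, integrate in time, and use $\|\theta(t)\|_{H^{-1}}\le\|\theta(t)\|\le e^{-R(\kappa)t}\|\theta(0)\|$.
\end{proof}

For $r=1$ the resulting length scale is at most of order $\kappa^{(1+\gamma)/2}$. The exponent can be brought arbitrarily close to $5/9$, whereas Batchelor's exponent is $1/2$.

\subsection{Ergodically driven flows}

Coherent sets over infinite time are usually studied for flows driven by an ergodic system \cite{FLS}. In that setting $-g(\kappa)$ is the top Lyapunov exponent of the transfer operator cocycle on $L^2_0$. Stationarity does not restore the conjecture.

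\begin{theorem}\label{thm:erg}
Let $d\ge2$ and let $(r,R)$ be admissible. There are $\kappa_0>0$ and a random smooth divergence-free velocity field on $\mathbb R\times\T^d$, stationary and ergodic in time, with the following properties. Each space-time derivative of order at most $r$ has a deterministic bound. Property 2 of Theorem \ref{thm:main} holds, with a deterministic constant in the bound on $D\Phi^{s,t}$ and with the return to the identity measured from a suitable random initial time. Almost surely,
\[
g(\kappa)\ge R(\kappa)\qquad\text{simultaneously for all }0<\kappa\le\kappa_0 .
\]
\end{theorem}
\begin{proof}
This is also proved in Appendix \ref{app:main}.
\end{proof}

Thus the decay rate of a smooth ergodic flow can grow like a negative power of $\kappa$, as is permitted by bounds of the type proved in \cite{HPRY}. A proof of the uniform bound for a particular random flow has to use more than regularity and ergodicity.

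\section{The construction of the flow}\label{sec:constr}

\subsection{Removing high wavenumbers}

Fix a smooth function $h$ on $\T$ with $h(y)=y$ for $|y|\le\pi/4+1/2$ and $h(y+\pi)=-h(y)$.

\begin{definition}
Let $i\ne j$, $\alpha>0$, $m\in\mathbb N$ and $T>0$. The \emph{sweep} in direction $e_i$ with these parameters consists of the two pulses
\[
\alpha\,\beta'(t/T)\,h(mx_j)\,e_i\qquad\text{and}\qquad\alpha\,\beta'(t/T)\,h(mx_j-\pi/2)\,e_i ,
\]
each of duration $T$, applied one after the other.
\end{definition}

The flow map of a sweep is the identity. The two profiles bend in different places. A particle can therefore avoid the damping \eqref{eq:kelvin} only by diffusing a distance of order $1/m$.

\begin{lemma}\label{lem:sweep}
There is a constant $c_0>0$, depending only on $\beta$, with the following property. The solution operator of a sweep conserves $k_i$, and on the span of the modes with $|k_i|\ge a$ its norm is at most
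\[
3\exp\Big(-c_0\min\Big\{\kappa a^2\alpha^2m^2T^3,\ \frac1{\kappa m^2T}\Big\}\Big).
\]
\end{lemma}
\begin{proof}
The proof is in Appendix \ref{app:sweep}.
\end{proof}

When the two terms in the minimum are equal, the exponent is $c_0a\alpha T$. A sweep thus damps the wavenumbers above $a$ at a rate proportional to $a\alpha$, which can be much larger than the velocity gradient.

\subsection{Expelling low wavenumbers}

Define $w$ on $[0,2\pi]$ by $w(0)=0$ and
\begin{equation}\label{eq:w}
w'(y)=-2+2\pi\beta\big(y-\tfrac14\big)+2\pi\beta\big(y-\tfrac\pi2-\tfrac14\big).
\end{equation}
The right-hand side has integral zero and equals $-2$ near both endpoints, so $w$ extends to a smooth function on $\T$. Modulo $2\pi$ it is the linear function $-2y$, except in two identical layers where it slips by a full period.

The two layers lie in $(\frac14,\frac\pi2-\frac14)$ and in the translate of this interval by $\frac\pi2$. Hence $w'(y+\frac\pi2)=w'(y)$ whenever $y$ is within distance $\frac14$ of $I=[0,\frac\pi2]\cup[\pi,\frac{3\pi}2]$. Also $w(\frac\pi2)-w(0)=\pi$ and $w(\frac{3\pi}2)-w(\pi)=-\pi$. It follows that
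\begin{equation}\label{eq:pair}
w\big(y+\tfrac\pi2+z\big)-w(y+z)=
\begin{cases}\ \ \pi,& y\in[0,\frac\pi2],\\ -\pi,& y\in[\pi,\frac{3\pi}2],\end{cases}
\qquad\text{for all }|z|\le\tfrac14 .
\end{equation}

\begin{definition}
Let $i\ne j$, $n,N\in\mathbb N$ and $T>0$. The \emph{slip} in direction $e_j$ with these parameters is the pulse
\[
(nT)^{-1}\beta(t/T)\,w(Nx_i)\,e_j,\qquad0\le t\le T .
\]
The \emph{reverse slip} is the same pulse with the opposite sign.
\end{definition}

Let $X_{j,n}$ be the closed span of the modes for which $k_j$ is an odd multiple of $n$.

\begin{lemma}\label{lem:slip}
Let $V$ be the solution operator of a slip, and let $P$ be the orthogonal projection onto the modes with $|k_i|<N/2$. For every $\kappa>0$ and every $\theta\in X_{j,n}$,
\[
\|PVP\theta\|\le2\exp\Big(-\frac1{64\kappa N^2T}\Big)\|\theta\| .
\]
\end{lemma}
\begin{proof}
The proof is in Appendix \ref{app:slip}.
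\end{proof}

The slip does not depend on $\kappa$, yet the error in Lemma \ref{lem:slip} vanishes to infinite order as $\kappa\to0$. The bound is also uniform over all odd multiples of $n$, however large.

\subsection{A block of flow for one range of diffusivities}

Apply a sweep, then a slip, then a second sweep. The first sweep leaves only small values of $k_i$. On $X_{j,n}$ the slip turns these into large values, which the second sweep removes. Repeating this for $n=1,2,4,\dots$ leaves only functions of very small period, and a few large-scale sweeps remove those.

The inputs to the procedure are an integer $r\ge1$, a power of two $D=2^q$, a diffusivity $\kappa_*$ and a duration $\ell$. For $m\in\{1,2,4,\dots,D\}$ put
\begin{equation}\label{eq:param}
T_m=\frac1{m\sqrt{\kappa_*D}},\qquad N_m=2Dm^r,\qquad T_m'=\frac{2N_m^r}{m},\qquad\tau=\frac{\ell}{d(q+1)} .
\end{equation}

\medskip
\noindent\textbf{Algorithm 1: a block.} Divide $[0,\ell]$ into $d(q+1)$ consecutive slots of length $\tau$. Fill each slot with as many complete copies of one \emph{round} as will fit, and set $u=0$ for the rest of the slot. The rounds are as follows.
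\begin{enumerate}
\item For $m=2,4,\dots,D$ in increasing order, and for $j=1,\dots,d$, use one slot. Choose any $i\ne j$. The round consists of a sweep, a slip, the same sweep again, and the reverse slip. The sweep has direction $e_i$, depends on $x_j$, and has parameters $\alpha=m^{-r}$, $m$, $T_m$. The slip has direction $e_j$, depends on $x_i$, and has parameters $n=m/2$, $N_m$, $T'_m$.
\item For $i=1,\dots,d$ in increasing order, use one slot. The round is a single sweep in direction $e_i$, depending on any other coordinate, with parameters $\alpha=1$, $m=1$, $T_1$.
\end{enumerate}

\begin{proposition}\label{prop:block}
There are constants $c_1,D_0>0$ depending only on $d$, and constants $C_s$ depending only on $s$, with the following property. Suppose that
\begin{equation}\label{eq:cond}
D\ge D_0,\qquad4^{r+3}D^{2r^2+6r+1}\kappa_*\le1,\qquad\ell\ge\kappa_*^{-1/2}.
\end{equation}
Then the block given by Algorithm 1 is smooth, vanishes near $t=0$ and $t=\ell$, and satisfies:
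\begin{enumerate}
\item its space-time derivatives of order $s\le r$ are bounded by $C_s$;
\item each round consists of at most six pulses and has the identity as its flow map;
\item $\sigma_\kappa(\ell)\le\exp(-c_1D\ell/\log D)$ for every $\kappa\in[\kappa_*,2\kappa_*]$.
\end{enumerate}
\end{proposition}
\begin{proof}
The proof is in Appendix \ref{app:block}.
\end{proof}

One block serves a whole dyadic interval of diffusivities, and its rate exceeds every power of $\log(1/\kappa_*)$ when $D$ is as large as \eqref{eq:cond} allows. We can therefore give the $j$th dyadic interval a fraction of order $j^{-2}$ of the time and still retain a large rate. This is how Theorems \ref{thm:main} and \ref{thm:erg} are deduced.

\begin{remark}
Repeating one block gives a time-periodic flow of period $\kappa_*^{-1/2}$, with derivative bounds independent of $\kappa_*$. For every $\kappa\in[\kappa_*,2\kappa_*]$, all its mean-zero Floquet modes decay at a rate of at least $c_1D/\log D$.
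\end{remark}

\section{Geometry and probability: interfaces do not bound the decay rate}\label{sec:geom}

Following \cite{FK}, the dynamic Cheeger constant over $[0,t]$ is
\[
\mathbf h^D_{[0,t]}=\inf_\Gamma\frac{\frac1t\int_0^t\mu_{d-1}(\Phi^{0,s}\Gamma)\,ds}{\min\{\mu(M_1),\mu(M_2)\}},
\]
where $\Gamma$ ranges over smooth hypersurfaces that separate $\T^d$ into $M_1$ and $M_2$, and $\mu_{d-1}$ is the induced surface measure. The first nontrivial eigenvalue $\lambda_{2,t}$ of the dynamic Laplacian is given by
\[
-\lambda_{2,t}=\inf_{0\ne f\in L^2_0\cap H^1}\ \frac1{t\|f\|^2}\int_0^t\|\nabla(f\circ\Phi^{s,0})\|^2\,ds .
\]
In a flow with bounded gradient both quantities grow at most exponentially in $t$. It is natural to hope that their growth rates, which do not involve $\kappa$, limit the rate at which coherent sets are destroyed. They do not.

\begin{corollary}\label{cor:geom}
For the flow of Theorem \ref{thm:main} there is a constant $C'$ such that
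\[
\mathbf h^D_{[0,t]}\le C'(1+t)^{12},\qquad-\lambda_{2,t}\le C'(1+t)^{24}\qquad(t>0).
\]
All Lyapunov exponents of particle trajectories vanish. Nevertheless, for $0<\kappa\le\kappa_0$, $t\ge1/\kappa$ and all measurable sets $A,A'$,
\[
\big|\langle\cL_\kappa(t)\mathbf 1_A,\mathbf 1_{A'}\rangle-\mu(A)\mu(A')\big|\le\tfrac14e^{-R(\kappa)t}.
\]
\end{corollary}
\begin{proof}
A volume-preserving map $\Phi$ multiplies surface measure by at most $\sup|D\Phi^{-1}|$. Apply property 2 of Theorem \ref{thm:main} to $\Gamma=\{x_1=0\}\cup\{x_1=\pi\}$ and to $f=\cos x_1$. The same property shows that the Lyapunov exponents vanish. The last bound is \eqref{eq:sets} combined with property 1.
\end{proof}

Without diffusion this flow does not mix at all, since every set returns to its original position infinitely often. With any sufficiently small positive diffusivity, all coherence is eventually lost at a rate of at least $R(\kappa)$.

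\section{Conclusions}

For fixed time and small diffusion, coherence is determined by the geometry of material interfaces \cite{F15,FK,KS}. We have shown that for long times neither the size of the velocity gradient nor the exponential growth rate of interfaces gives a bound on the decay of coherence that is uniform in the diffusivity. One explicit flow, which may be taken ergodic, violates the Batchelor bound for all initial data and all small diffusivities.

The result has limits. The flow is not time-periodic, and \eqref{eq:conj} is not decided here for a fixed time-periodic flow. The cancellation uses exact local symmetries of non-analytic profiles, and we make no claim about perturbations of the flow or about analytic flows. The threshold $\kappa_0$ given by the proof is far below the range of simulation. We do not expect the exponent $1/9$ to be optimal, and we do not know whether a polynomial rate is possible with all derivatives bounded.

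\section*{Appendix}
\appendix

\section{The proof of Lemma \ref{lem:sweep}}\label{app:sweep}

Both pulses conserve $k_l$ for all $l\neq j$. By the direct sum decomposition in Section \ref{sec:primer}, it suffices to bound $K_2K_1$ on $L^2(\T)$. Here $K_1,K_2$ are the operators \eqref{eq:fk} for the two pulses, at a fixed value of $k_i$ with $|k_i|\ge a$. Put
\[
\delta=\frac1{4m},\qquad\varepsilon_1=\exp(-c_\beta\kappa a^2\alpha^2m^2T^3),\qquad\varepsilon_2=2\exp\Big(-\frac1{64\kappa m^2T}\Big).
\]
By \eqref{eq:exit}, the event $\sup_{t\le T}|B_t|\ge\delta$ has probability at most $\varepsilon_2$. The sets
\[
G_1=\{y:\dist(my,\pi\Z)\le\pi/4\},\qquad G_2=\{y:\dist(my-\pi/2,\pi\Z)\le\pi/4\}
\]
cover the circle. For $l=1,2$ and $y\in G_l$, the profile of the $l$th pulse is affine on $[y-2\delta,y+2\delta]$, with slope $\pm\alpha m$.

Suppose that $\dist(y,G_l)\le\delta$. In the formula \eqref{eq:fk} for $K_l\phi(y)$, replace the profile by the affine function that agrees with it on $[y-\delta,y+\delta]$. This changes the expectation by at most $2\varepsilon_2\|\phi\|_\infty$. By \eqref{eq:kelvin},
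\begin{equation}\label{eq:local}
|K_l\phi(y)|\le(\varepsilon_1+2\varepsilon_2)\|\phi\|_\infty\qquad\text{whenever }\dist(y,G_l)\le\delta .
\end{equation}

If $y\in G_2$, then \eqref{eq:local} with $l=2$ gives $|K_2K_1\phi(y)|\le(\varepsilon_1+2\varepsilon_2)\|\phi\|_\infty$. If $y\in G_1$, use $|K_2K_1\phi(y)|\le\E|K_1\phi(y+B_T)|$ and apply \eqref{eq:local} with $l=1$ on the event $|B_T|\le\delta$. This gives the bound $(\varepsilon_1+3\varepsilon_2)\|\phi\|_\infty$.

Thus $K_2K_1$ has norm at most $\varepsilon_1+3\varepsilon_2$ on $L^\infty$, and it has norm at most $1$ on $L^1$. By the Riesz--Thorin theorem its norm on $L^2$ is at most $(\varepsilon_1+3\varepsilon_2)^{1/2}$. The lemma follows with $c_0=\frac12\min\{c_\beta,\frac1{64}\}$. \qed

\section{The proof of Lemma \ref{lem:slip}}\label{app:slip}

The slip conserves $k_l$ for all $l\ne i$. Fix these wavenumbers, with $k_j=n\nu$ and $\nu$ odd, and let $K$ be the corresponding operator in the variable $y=x_i$. Put $\tilde\beta(t)=T^{-1}\beta(1-t/T)$, so that $\int_0^T\tilde\beta=1$. For $p\in\Z$, formula \eqref{eq:fk} gives
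\[
K(e^{\ii p\,\cdot})(y)=e^{\ii py}\,\E F_p(Ny),\qquad
F_p(z)=e^{\ii pB_T}\exp\Big(-\ii\nu\int_0^T\tilde\beta(t)\,w(z+NB_t)\,dt\Big).
\]
The function $F_p$ has period $2\pi$, so $K(e^{\ii p\,\cdot})$ has all its wavenumbers in $p+N\Z$. If $|p|<N/2$, then $p$ is the only element of $p+N\Z$ with modulus less than $N/2$. Hence $PKP$ is diagonal in the Fourier basis, with entries
\[
\E\Big[\frac1{2\pi}\int_0^{2\pi}F_p(z)\,dz\Big],\qquad|p|<N/2 .
\]

Consider a path with $\sup_{t\le T}|NB_t|\le\frac14$, and let $z\in I$. By \eqref{eq:pair}, replacing $z$ by $z+\frac\pi2$ changes the integral in the exponent of $F_p$ by $\pi$ or $-\pi$. Since $\nu$ is odd,
\[
F_p(z+\tfrac\pi2)=-F_p(z)\qquad(z\in I).
\]
The sets $I$ and $I+\frac\pi2$ partition the circle up to endpoints. Therefore $\int_0^{2\pi}F_p=0$ for every such path.

For all other paths $|F_p|=1$. By \eqref{eq:exit} with $\delta=1/(4N)$, these paths have probability at most $2\exp(-1/(64\kappa N^2T))$. This bounds every diagonal entry, uniformly in the fixed wavenumbers, and proves the lemma. \qed

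\section{The proof of Proposition \ref{prop:block}}\label{app:block}

Let $\kappa\in[\kappa_*,2\kappa_*]$ and put $c=\min\{c_0/2,1/128\}$. We take $D_0$ so large that, for $D=2^q\ge D_0$,
\begin{equation}\label{eq:D0}
\sqrt D\ge12d(q+1),\qquad8\le e^{cD/2},\qquad q+d\le e^{cD/4}.
\end{equation}

\subsection{Durations and regularity}

The definition of $T_m$ gives
\begin{equation}\label{eq:balance}
\kappa_*D^2m^2T_m^3=DT_m=\frac1{\kappa_*m^2T_m}.
\end{equation}
We claim that for $2\le m\le D$,
\begin{equation}\label{eq:slipgain}
\frac1{\kappa_*N_m^2T'_m}\ge DT_m .
\end{equation}
Indeed, the ratio of the right-hand side to the left-hand side is
\[
\frac{2(\kappa_*D)^{1/2}N_m^{r+2}}{m^2}=2^{r+3}\kappa_*^{1/2}D^{r+5/2}m^{r^2+2r-2}\le2^{r+3}\kappa_*^{1/2}D^{r^2+3r+1/2},
\]
which is at most $1$ by \eqref{eq:cond}.

Equations \eqref{eq:balance} and \eqref{eq:slipgain} give $T'_m\le T_mm^2/N_m^2\le T_m$. Clearly $T'_m\ge1$. Hence every pulse lasts at least one unit of time, and a round with parameter $m$ lasts at most $6T_m$. By \eqref{eq:cond} and \eqref{eq:D0} we have $\tau\ge12T_1\ge12T_m$. So a slot with parameter $m$ contains at least $\tau/(12T_m)$ rounds.

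The amplitude of a slip is $(nT_m')^{-1}=N_m^{-r}$. Every pulse therefore has the form $\pm\lambda^{-r}\chi(t/T)f(\lambda x_l)e_{l'}$ with $\lambda\ge1$ and $T\ge1$. Here $\chi$ is $\beta$ or $\beta'$, and $f$ is $h$, $h(\cdot-\pi/2)$ or $w$. This proves property 1, and shows that the block is smooth and vanishes near its endpoints. Property 2 holds because sweeps have the identity as flow map and the reverse slip undoes the slip.

\subsection{One slot}

Consider the slot $(m,j)$ in step 1 of Algorithm 1, and let $n=m/2$. Let $S$ and $V$ be the solution operators of its sweep and its slip. Let $P$ be the projection onto the modes with $|k_i|<N_m/2=Dm^r$. The profiles have periods $2\pi/m$ and $2\pi/N_m$, and $m$ divides $N_m$. So all the pulses conserve $k$ modulo $m\Z^d$. In particular they preserve $X_{j,n}$, as does $P$.

Apply Lemma \ref{lem:sweep} with $a=Dm^r$, so that $a\alpha=D$. Apply also Lemma \ref{lem:slip}. By \eqref{eq:balance} and \eqref{eq:slipgain},
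\[
\|S(1-P)\|=\|(1-P)S\|\le3e^{-cDT_m},\qquad\|PVP|_{X_{j,n}}\|\le2e^{-cDT_m}.
\]
Now
\[
SVS=S(1-P)VS+SPV(1-P)S+S(PVP)S .
\]
The reverse slip is a contraction. Hence on $X_{j,n}$ one round has norm at most $8e^{-cDT_m}$, which is at most $e^{-cDT_m/2}$ by \eqref{eq:D0}. Rounds preserve $X_{j,n}$. It follows that on $X_{j,n}$ the whole slot has norm at most
\[
\eta:=e^{-cD\tau/24}.
\]

In the same way, apply Lemma \ref{lem:sweep} with $a=D$ and $\alpha=m=1$. It shows that the $i$th slot in step 2 has norm at most $\eta$ on the span of the modes with $|k_i|\ge D$.

\subsection{The whole block}

We work in $L^2_0$. Let $\Pi_n$ be the projection onto the modes with $k\in n\Z^d\setminus\{0\}$, so that $\Pi_1$ is the identity. Let $A_m$ be the solution operator across the $d$ slots with parameter $m\geq 2$, and let $n=m/2$.

Each of these slots conserves $k$ modulo $m\Z^d$. A residue class contained in $n\Z^d\setminus m\Z^d$ has some coordinate $k_j\equiv n\pmod m$, so its modes lie in $X_{j,n}$. On the span of that class, the slot $(m,j)$ has norm at most $\eta$ and the other slots are contractions. Different classes are orthogonal. Therefore
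\[
\|(1-\Pi_m)A_m\Pi_n\|=\|A_m(\Pi_n-\Pi_m)\|\le\eta .
\]
By induction over $m=2,4,\dots,D$,
\begin{equation}\label{eq:cascade}
\|(1-\Pi_D)A_D\cdots A_4A_2\|\le q\eta .
\end{equation}

Let $A_{\rm f}$ be the solution operator across the last $d$ slots, and let $\theta$ be in the range of $\Pi_D$. Write $\theta=\sum_{i=1}^d\theta_i$, where $\theta_i$ contains the modes with $k_1=\dots=k_{i-1}=0$ and $k_i\ne0$. These modes have $|k_i|\ge D$. In the first $i-1$ of the last slots, the velocity points in directions on which $\theta_i$ does not depend. So $\theta_i$ evolves there by the heat equation and keeps its Fourier support. The $i$th slot then reduces its norm by the factor $\eta$. Hence $\|A_{\rm f}\Pi_D\|\le d\eta$.

Combining this with \eqref{eq:cascade}, and using \eqref{eq:D0} together with $\tau\ge12$, we find
\[
\sigma_\kappa(\ell)\le(q+d)\eta\le e^{-cD\tau/48}=\exp\Big(-\frac{cD\ell}{48d(q+1)}\Big).
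\]
Since $q=\log_2D$, this is property 3. \qed

\section{The proofs of Theorems \ref{thm:main} and \ref{thm:erg}}\label{app:main}

\subsection{The choice of blocks}

For large integers $j$, put
\[
\kappa_j=2^{-j},\qquad\ell_j=2^j/j^2,\qquad R_j=\sup\{R(\kappa):\kappa_j\le\kappa\le2\kappa_j\},
\]
and let $D_j$ be the least power of two that is at least $j^4R_j$. We choose integers $r_j\geq1$ such that
\begin{equation}\label{eq:rj}
4^{r_j+3}D_j^{2r_j^2+6r_j+1}\le2^j .
\end{equation}
In case (a) take $r_j=r$. Since $D_j\le2j^42^{\gamma j}$ and $\gamma(2r^2+6r+1)<1$, inequality \eqref{eq:rj} holds for large $j$. In case (b) let $r_j$ be the largest positive integer satisfying \eqref{eq:rj}. Since $\log D_j=o(j)$, this is well defined for large $j$, and $r_j\to\infty$.

Fix $j_0\ge16$ so large that, for all $j\ge j_0$, the integer $r_j$ is defined, $D_j\ge D_0$ and $c_1j\ge1$. For these $j$ we have $\ell_j\ge\kappa_j^{-1/2}$ and $\log D_j\le j$. Let $\mathcal B_j$ be the block with inputs $r_j,D_j,\kappa_j,\ell_j$. Then
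\[
\frac{c_1D_j\ell_j}{\log D_j}\ge c_1j\,2^jR_j\ge2^jR_j .
\]
By Proposition \ref{prop:block}, for $\kappa\in[\kappa_j,2\kappa_j]$ the solution operator across $\mathcal B_j$ has norm on $L^2_0$ at most
\begin{equation}\label{eq:gain}
\exp(-2^jR_j).
\end{equation}
At every diffusivity, every block and every part of a block acts as a contraction.

Any concatenation of these blocks is smooth. Its derivatives of order $s\le r$ are bounded independently of the concatenation. Indeed, the bound $C_s$ applies to each $\mathcal B_j$ with $r_j\ge s$, and only finitely many $j$ have $r_j<s$.

Such a concatenation also has the stretching bound in property 2 of Theorem \ref{thm:main}. Complete rounds have the identity as flow map, and the time interval between $s$ and $t$ meets at most two rounds that it does not contain. So $\Phi^{s,t}$ is a composition of at most twelve shear maps. Each comes from a pulse, or part of one, lasting at most $|t-s|$, and so has derivative bounded by $1+C|t-s|$. Finally, the flow map from the start of any block to the end of any later block is the identity.

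Put $\kappa_0=2^{-j_0}$. Every $\kappa\le\kappa_0$ lies in $[\kappa_j,2\kappa_j]$ for some $j\ge j_0$.

\subsection{The deterministic flow}

Define finite sequences of blocks by
\[
W_{j_0}=\mathcal B_{j_0},\qquad W_{J+1}=W_J\,W_J\,\mathcal B_{J+1}.
\]
Each $W_J$ is an initial segment of $W_{J+1}$, so together they define a velocity field $u$ on $[0,\infty)\times\T^d$. By induction, $W_J$ contains $2^{J-j}$ copies of $\mathcal B_j$ for $j_0\le j\le J$, and its duration is
\[
|W_J|=2^J\sum_{j=j_0}^Jj^{-2}<2^{J-1}.
\]

Let $\kappa\in[\kappa_j,2\kappa_j]$ with $j\ge j_0$, and let $t\ge1/\kappa$. Then $t\ge2^{j-1}>|W_j|$, so there is $J\ge j$ with $|W_J|\le t<|W_{J+1}|<2^J$. The interval $[0,t]$ contains at least $2^{J-j}$ complete copies of $\mathcal B_j$. By \eqref{eq:gain},
\[
\sigma_\kappa(t)\le\exp(-2^{J-j}\,2^jR_j)\le e^{-R(\kappa)t}.
\]
This proves Theorem \ref{thm:main}. \qed

\subsection{The ergodic flow}

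Let $(\xi_l)_{l\in\Z}$ be independent, with $\mathbb P(\xi_l=j)=2^{j_0-1-j}$ for $j\ge j_0$. The mean duration of $\mathcal B_{\xi_0}$ is
\[
\bar\ell=2^{j_0-1}\sum_{j\ge j_0}j^{-2}\le2^{j_0-1}.
\]
Since $\bar\ell$ is finite, the suspension flow over the shift of $(\xi_l)$ with roof function $\ell_{\xi_0}$ preserves a probability measure. It is ergodic because the shift is. A point of the suspension specifies a concatenation of the blocks $\mathcal B_{\xi_l}$ together with a time origin inside $\mathcal B_{\xi_0}$. This defines a stationary ergodic velocity field. The deterministic bounds were established above, and the return to the identity is measured from the end of $\mathcal B_{\xi_0}$.

By the strong law of large numbers, the following holds almost surely for all $j\ge j_0$ at once. As $t\to\infty$, the number of complete copies of $\mathcal B_j$ in $[0,t]$, divided by $t$, converges to
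\[
2^{j_0-1-j}/\bar\ell\ \ge\ 2^{-j}.
\]
On this event, \eqref{eq:gain} gives $g(\kappa)\ge R_j\ge R(\kappa)$ for every $j\ge j_0$ and every $\kappa\in[\kappa_j,2\kappa_j]$. This proves Theorem \ref{thm:erg}. \qed

\begin{thebibliography}{99}
\bibitem{ACM} G.~Alberti, G.~Crippa and A.~L.~Mazzucato. Exponential self-similar mixing by incompressible flows. \emph{J. Amer. Math. Soc.} 32 (2019), 445--490.
\bibitem{AX} C.~An and X.~Xu. Lower bounds for advection-diffusion equations: an exploration with AI-generated proofs. arXiv:2605.20623.
\bibitem{AFOG} T.~M.~Antonsen, Z.~Fan, E.~Ott and E.~Garcia-Lopez. The role of chaotic orbits in the determination of power spectra of passive scalars. \emph{Phys. Fluids} 8 (1996).
\bibitem{Bat} G.~K.~Batchelor. Small-scale variation of convected quantities like temperature in turbulent fluid. Part 1. \emph{J. Fluid Mech.} 5 (1959), 113--133.
\bibitem{CZD} M.~Coti Zelati and T.~D.~Drivas. A stochastic approach to enhanced diffusion. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 22 (2021).
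\bibitem{DJ} M.~Dellnitz and O.~Junge. On the approximation of complicated dynamical behavior. \emph{SIAM J. Numer. Anal.} 36 (1999), 491--515.
\bibitem{EZ} T.~M.~Elgindi and A.~Zlato\v s. Universal mixers in all dimensions. \emph{Adv. Math.} 356 (2019).
\bibitem{FI} Y.~Feng and G.~Iyer. Dissipation enhancement by mixing. \emph{Nonlinearity} 32 (2019).
\bibitem{F13} G.~Froyland. An analytic framework for identifying finite-time coherent sets in time-dependent dynamical systems. \emph{Physica D} 250 (2013), 1--19.
\bibitem{F15} G.~Froyland. Dynamic isoperimetry and the geometry of Lagrangian coherent structures. \emph{Nonlinearity} 28 (2015).
\bibitem{FK} G.~Froyland and E.~Kwok. A dynamic Laplacian for identifying Lagrangian coherent structures on weighted Riemannian manifolds. arXiv:1610.01128.
\bibitem{FLS} G.~Froyland, S.~Lloyd and N.~Santitissadeekorn. Coherent sets for nonautonomous dynamical systems. \emph{Physica D} 239 (2010).
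\bibitem{HPRY} M.~Hairer, S.~Punshon-Smith, T.~Rosati and J.~Yi. Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations. arXiv:2411.10419.
\bibitem{HV} P.~H.~Haynes and J.~Vanneste. What controls the decay of passive scalars in smooth flows? \emph{Phys. Fluids} 17 (2005).
\bibitem{HX} Y.~Huang and X.~Xu. Exponential lower bounds for the advection-diffusion equation with shear flows. Preprint, 2025.
\bibitem{KS} D.~Karrasch and N.~Schilling. A Lagrangian perspective on nonautonomous advection-diffusion processes in the low-diffusivity limit. arXiv:2102.04777.
\bibitem{Kelvin} Lord Kelvin. Stability of fluid motion: rectilineal motion of viscous fluid between two parallel planes. \emph{Phil. Mag.} 24 (1887), 188--196.
\bibitem{MD} C.~J.~Miles and C.~R.~Doering. Diffusion-limited mixing by incompressible flows. \emph{Nonlinearity} 31 (2018).
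\bibitem{Pie} R.~T.~Pierrehumbert. Tracer microstructure in the large-eddy dominated regime. \emph{Chaos Solitons Fractals} 4 (1994).
\bibitem{Poon} C.-C.~Poon. Unique continuation for parabolic equations. \emph{Comm. Partial Differential Equations} 21 (1996), 521--539.
\bibitem{Rowan} K.~Rowan. Superexponential dissipation enhancement on $\T^d$. arXiv:2509.02081.
\bibitem{Stacy} D.~Stacy. Lyapunov exponents for passive scalars in white-in-time flows. arXiv:2609.26588.
\end{thebibliography}

\end{document}
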